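# Cycles only help: the extremal widths of sparse graphs via the universal cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any cut a local algorithm achieves on the infinite $d$-regular tree can be matched in every large graph of maximum degree $d$, with no girth assumption. Combined with known results on spin glasses, this determines the constant in Alon's edge-expansion theorem: the best edge expansion of large $d$-regular graphs is $d/2-(\mathsf P_*+o(1))\sqrt d$, where $\mathsf P_*\approx0.7632$ is the Parisi constant. The maximum bisection width and cutwidth are determined to the same order. We also show that graphs with $m$ edges have pathwidth at most $2m/15+o(m)$, and that large subcubic graphs have pathwidth at most $0.1319n$. The last bound proves a conjecture of Gaspers.

## 1. Introduction

Write tw, pw, cw and bw for treewidth, pathwidth, cutwidth and bisection width. Thus $\mathrm{tw}\le\mathrm{pw}\le\mathrm{cw}$ and $\mathrm{bw}\le\mathrm{cw}$. The edge expansion of an $n$-vertex graph is
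$$h(G)=\min_{0<|S|\le n/2}\frac{e(S,\bar S)}{|S|}.$$

Joret and Wood [JW] proved that deleting at most $\frac3{16}(m+1)$ vertices from a connected graph with $m$ edges leaves treewidth at most 2. The question behind this line of work is how large the width of a sparse graph can be. Deleting vertices to reach bounded treewidth cannot beat the coefficient $1/6$ [BEZ], so further progress needs good balanced cuts.

### Previous results

**Small degree.** The long-standing bounds were $\mathrm{tw}\le\frac{13}{75}m+o(m)$ [SS] and, for maximum degree 3, $\mathrm{bw},\mathrm{pw}\le n/6+o(n)$ [MP, FH]. In November 2026, Gaspers [G] improved these to $\frac7{48}m+o(n)$ and $(0.13982\ldots+o(1))n$ by thresholding a Gaussian process. He conjectured a pathwidth bound for cubic graphs with coefficient approximately $0.1322$. Random cubic graphs give the lower bound $0.103295n$ [LM].

**Large degree.** Alon [A] proved that large $d$-regular graphs have $h\le d/2-c\sqrt d$ for an absolute constant $c>0$. This is tight up to the value of $c$ [B]. The best previous value, $2/\pi-o(1)\approx0.6366$, follows from [G].

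Random regular graphs have bisection width $(d/4-\frac12\mathsf P_*\sqrt d+o(\sqrt d))n$, where $\mathsf P_*$ is the ground-state energy of the Sherrington–Kirkpatrick model [DMS]. El Alaoui, Montanari and Sellke [EMS] matched this on locally treelike graphs by a nonlinear local algorithm. Their result rests on an assumption since proved in [C].

The strongest methods have thus been confined to graphs with few short cycles. We remove this restriction for all local algorithms at once.

### New results

Give the vertices of the $d$-regular tree $T_d$ independent uniform labels $\omega_v\in(0,1)$. A *local rule* selects a vertex set, deciding each vertex by the same Borel function of its labelled rooted ball of some fixed radius.

- Its *density* is $\alpha=\mathbb P(v\text{ is selected})$.
- Its *cost* is $c=\frac d2\,\mathbb P(\text{exactly one end of a given edge is selected})$.
- It is *odd* if replacing every $\omega_v$ by $1-\omega_v$ almost surely complements the selected set.

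**Theorem 1 (transfer).** Fix a local rule on $T_d$ with density $\alpha$ and cost $c$. Every $n$-vertex graph $G$ of maximum degree at most $d$ has a set $S$ of $\lfloor\alpha n\rfloor$ vertices with
$$e(S,\bar S)\le cn+O(\sqrt{n\log n}).$$
If the rule is odd, then also $\mathrm{cw}(G)\le cn+O(\sqrt{n\log n})$.

Consider the maxima of $h(G)$, $\mathrm{bw}(G)/n$ and $\mathrm{cw}(G)/n$ over $n$-vertex graphs of maximum degree at most $d$. Let $H_d$, $B_d$ and $C_d$ be their upper limits as $n\to\infty$.

**Theorem 2 (sharp constant).** As $d\to\infty$,
$$H_d=\frac d2-(\mathsf P_*+o(1))\sqrt d,\qquad B_d,\ C_d=\frac d4-\Big(\frac{\mathsf P_*}2+o(1)\Big)\sqrt d .$$
Random $d$-regular graphs attain all three values to this order.

**Theorem 3 (small degree).**

(a) Every graph with $m$ edges has $\mathrm{tw}\le\mathrm{pw}\le\frac2{15}m+o(m)$.

(b) For all large $n$, every $n$-vertex graph of maximum degree at most 3 has cutwidth at most $0.1319n$. The same bound therefore holds for pathwidth, treewidth and bisection width.

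Theorem 2 uses four external results, stated in Section 4. One of them is from the 2026 preprint [C]. Theorems 1 and 3 use none of them. The optimal constants in Theorem 3 remain open.

## 2. Symmetrizing along the fibres of a cover

We first allow irregular trees, and rules that select edges. A *site* is a vertex or an edge. An *$R$-local rule* on a tree $T$ is a family of Borel events $A_s\subseteq(0,1)^{V(T)}$, indexed by the vertices or by the edges, such that:

- $A_s$ depends only on the labels within distance $R$ of $s$;
- $A_{\gamma s}=\gamma A_s$ for every automorphism $\gamma$ of $T$, acting by permuting coordinates.

Let $\iota$ replace every coordinate $x$ by $1-x$. An event $A$ is *odd* if $A=\iota(A^c)$ up to a null set.

**Theorem 4.** Let $G$ be a finite connected graph with universal cover $\varphi:T\to G$, and let $(A_s)$ be an $R$-local rule on $T$. There are Borel events $A^*_x\subseteq(0,1)^{V(G)}$, indexed by the corresponding sites of $G$, with the following properties.

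1. $A_x^*$ depends only on the coordinates within distance $R$ of $x$.
2. $\mathbb P(A^*_{\varphi(s)})=\mathbb P(A_s)$ for every $s$.
3. For every finite nonempty set $K$ of indices,
$$\mathbb P\Big(\bigcup_{s\in K}A^*_{\varphi(s)}\Big)\le\mathbb P\Big(\bigcup_{s\in K}A_s\Big),\qquad 
\mathbb P\Big(\bigcap_{s\in K}A^*_{\varphi(s)}\Big)\ge\mathbb P\Big(\bigcap_{s\in K}A_s\Big).$$
4. If $A_s$ is odd, then so is $A^*_{\varphi(s)}$.

The proof applies the classical Steiner symmetrization, treating all the labels in one fibre as a single coordinate.

*Proof.* Let $V(G)=\{1,\dots,n\}$, and put
$$\Omega_i=(0,1)^{\varphi^{-1}(i)},\qquad \Xi_i=(0,1)^i\times\Omega_{i+1}\times\dots\times\Omega_n,$$
with the product measures. So $\Xi_0$ is the label space of $T$, and $\Xi_n$ is the label space of $G$. For Borel $A\subseteq\Xi_{i-1}$, define
$$\ell_A(t_{<i},\omega_{>i})=\mathbb P\{\omega_i\in\Omega_i:(t_{<i},\omega_i,\omega_{>i})\in A\},$$
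$$S_iA=\{(t_{<i},t_i,\omega_{>i})\in\Xi_i:\ t_i<\ell_A(t_{<i},\omega_{>i})\}.$$
Put $A^*=S_n\cdots S_1A$ for $A\subseteq\Xi_0$.

*Measure and inclusion.* By Fubini's theorem, $S_iA$ is Borel and has the same measure as $A$. Also, $S_i$ preserves inclusion and equality up to null sets. The same statements therefore hold for $A\mapsto A^*$.

*Independence of the lift.* A deck transformation $\gamma$ preserves each fibre, so it acts on each $\Omega_j$ separately and preserves its measure. Let it act on $\Xi_i$ by fixing the first $i$ coordinates. Then $S_i(\gamma A)=\gamma S_iA$. The action on $\Xi_n$ is trivial, so
$$(\gamma A)^*=A^*.$$
Deck transformations act transitively on the lifts of any site. Hence $A^*_{\varphi(s)}:=(A_s)^*$ is well defined, and property 2 holds.

*Unions and intersections.* Since inclusion is preserved,
$$\bigcup_{s\in K}(A_s)^*\subseteq\Big(\bigcup_{s\in K}A_s\Big)^*,\qquad 
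\bigcap_{s\in K}(A_s)^*\supseteq\Big(\bigcap_{s\in K}A_s\Big)^*.$$
Taking measures gives property 3.

*Locality.* If $A$ does not depend on the $j$th factor, then neither does $S_iA$. This is clear for $j\ne i$. For $j=i$ it holds because $\ell_A\in\{0,1\}$. Since $\varphi$ does not increase distances, property 1 follows.

*Oddness.* We have $\ell_{\iota(A^c)}=1-\ell_A\circ\iota$. Hence $S_i(\iota(A^c))=\iota((S_iA)^c)$ up to a null set, which gives property 4. ∎

The probability that the sites in $K$ do not all receive the same decision is $\mathbb P(\bigcup A_s)-\mathbb P(\bigcap A_s)$. By property 3, **this probability does not increase on passing from $T$ to $G$**. For disconnected graphs we apply the theorem to each component.

## 3. From one cut to an ordering

Let $f$ be a symmetric submodular function on the subsets of a finite set $U$. Its *width* is the least $k$ for which $U$ has an ordering with $f(X)\le k$ for every prefix $X$. We use two examples.

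- **(V)** $U=V(G)$ and $f(X)=e(X,\bar X)$. The width is $\mathrm{cw}(G)$.
- **(E)** $U=E(G)$ and $f(X)$ counts the vertices incident with edges of both $X$ and $\bar X$.

In case (E), $\mathrm{pw}(G)\le\mathrm{width}(f)+1$. Indeed, take as the $i$th bag the ends of the $i$th edge together with the vertices counted by $f$ at the $i$th prefix.

The next lemma says that it suffices to move a set to its complement. Its proof is the blockage argument of Bienstock, Robertson, Seymour and Thomas [BRST].

**Lemma 5.** Suppose that $X_0,\dots,X_N\subseteq U$ satisfy $X_N=\bar X_0$, $|X_i\triangle X_{i+1}|\le1$ and $f(X_i)\le k$ for all $i$. Then $f$ has width at most $k$.

*Proof.* Call $X$ *light* if $f(X)\le k$. The empty set is light, since it minimizes $f$. A *sweep* is a nonempty increasing sequence of light sets that adds at most one element at each step. Complementing and reversing a sweep gives a sweep.

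Suppose there is no sweep from $\emptyset$ to $U$. Choose a maximal family $\mathcal F\ni\emptyset$ of light sets such that:

- every light subset of a member is a member;
- no sweep runs from a member to the complement of a member.

Such a family exists, since $\{\emptyset\}$ qualifies. It contains no complementary pair.

We claim that $A\in\mathcal F$ or $\bar A\in\mathcal F$ for every light $A$. Otherwise, choose minimal light sets $P\subseteq A$ and $Q\subseteq\bar A$ outside $\mathcal F$. The family $\mathcal F\cup\{P\}$ satisfies the first condition, so it violates the second. No sweep runs from $P$ to $\bar P$, because $P\neq\emptyset$. Hence there is a sweep $(P_i)$ from $P$ to $\bar Y$ for some $Y\in\mathcal F$. Likewise, there is a sweep from $Q$ to $\bar X$ for some $X\in\mathcal F$.

Choose $Z$ minimizing $f$ subject to $P\subseteq Z\subseteq\bar Q$. Then $f(P_i\cap Z)\ge f(Z)$, so submodularity gives $f(P_i\cup Z)\le f(P_i)$. Thus $(P_i\cup Z)$ is a sweep from $Z$ to the complement of $Y\setminus Z$. Symmetrically, there is a sweep from $\bar Z$ to the complement of $X\cap Z$, and hence a sweep from $X\cap Z$ to $Z$.

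Concatenating gives a sweep from $X\cap Z$ to the complement of $Y\setminus Z$. Both $X\cap Z$ and $Y\setminus Z$ are light subsets of members, so they lie in $\mathcal F$. This contradiction proves the claim.

Now let $X$ and $X'=X\cup\{u\}$ be light. If $X'\in\mathcal F$, then $X\in\mathcal F$. If $X\in\mathcal F$, then $\overline{X'}\notin\mathcal F$, so $X'\in\mathcal F$. Membership in $\mathcal F$ is therefore constant along $X_0,\dots,X_N$. But exactly one of $X_0$ and $\bar X_0$ is a member, a contradiction. ∎

**Lemma 6.** Let $G$ have $n\ge2$ vertices and maximum degree at most $d$, and let $(U,f)$ be as in (V) or (E). Let $X(t)\subseteq U$ be determined by independent uniform variables $t_1,\dots,t_N$. Suppose that the membership of each element depends on at most $D$ variables, and that each variable affects at most $D$ elements. Then, with constants depending only on $d$ and $D$:

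1. With probability at least $1-n^{-3}$, both $|X|$ and $f(X)$ are within $O(\sqrt{n\log n})$ of their means.
2. If $X(\iota t)=U\setminus X(t)$ almost surely, then $\mathrm{width}(f)\le\mathbb Ef(X)+O(\sqrt{n\log n})$.

*Proof.* After discarding unused variables, $N=O(n)$. Changing one variable changes $|X|$ and $f(X)$ by $O(1)$. So part 1 is the bounded differences inequality.

For part 2, let $t^{(j)}=(1-t_1,\dots,1-t_j,t_{j+1},\dots,t_N)$ for $0\le j\le N$. Each $t^{(j)}$ is uniformly distributed. By part 1 and a union bound, there is a $t$ for which the first and last of the sets $X(t^{(j)})$ are complementary and
$$f(X(t^{(j)}))\le\mathbb Ef(X)+O(\sqrt{n\log n})\quad\text{for all }j.$$
Consecutive sets differ in at most $D$ elements. Making these changes one at a time adds only $O(1)$ to the bound. Now apply Lemma 5. ∎

**Proof of Theorem 1.** Embed $G$ in a finite $d$-regular graph. Apply Theorem 4 to that graph, and let $X$ be the set of selected vertices that lie in $G$. Then $\mathbb E|X|=\alpha n$. Each edge is cut with probability at most $2c/d$, so $\mathbb E\,e(X,\bar X)\le cn$.

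Lemma 6 applies, with $D$ depending only on $d$ and the radius of the rule. Part 1 gives the required set, after adding or removing $O(\sqrt{n\log n})$ vertices. For odd rules, part 2 gives the cutwidth bound. ∎

## 4. The sharp constant for large degree

We use the following results.

**(R1)** The minimizer of the zero-temperature Parisi functional of the zero-field Sherrington–Kirkpatrick model is strictly increasing on $[0,1)$. This is [C, Theorem 1.3], which builds on Lopatto [Lo]. It is also proved in [O].

**(R2)** Given (R1), for every $\varepsilon>0$ and all large $d$ there is a local rule on $T_d$ of density $1/2$ whose $\pm1$-valued output satisfies
$$\tfrac d2\,\mathbb E[\sigma_u\sigma_v]\ge(\mathsf P_*-\varepsilon)\sqrt{d-1}$$
for adjacent $u,v$. This is the main theorem of [EMS], applied to graphs of growing girth. Their Assumption 1 is (R1).

**(R3)** With probability tending to 1 as $n\to\infty$, a random $d$-regular graph has bisection width $(d/4-\frac12\mathsf P_*\sqrt d+o_d(\sqrt d))n$ [DMS].

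**(R4)** With probability tending to 1, its second adjacency eigenvalue is at most $2\sqrt d$ [F].

**Proof of Theorem 2.** Clearly $H_d/2\le B_d\le C_d$. It suffices to bound $C_d$ from above and $H_d$ from below.

*Upper bound.* Transfer the rule (R2) to a graph $G$ of maximum degree at most $d$, as in the proof of Theorem 1. This gives a random set $X$ containing each vertex with probability $1/2$. By property 3, every edge $uv$ satisfies
$$\mathbb P(u,v\in X),\ \mathbb P(u,v\notin X)\ \ge\ \frac{1+\kappa}4,\qquad \kappa=\frac{2\mathsf P_*-o_d(1)}{\sqrt d}.$$

Take new independent uniform labels $\eta_v$. List $X$ by increasing $\eta$, followed by $\bar X$ by decreasing $\eta$. Each prefix is a set $\{v\in X:\eta_v\le\tau\}$ or the complement of a set $\{v\notin X:\eta_v\le\tau\}$. For fixed $\tau$, either set cuts a given edge with probability at most
$$\tau-\frac{1+\kappa}2\tau^2\le\frac1{2(1+\kappa)}.$$

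Apply Lemma 6(1) at $\tau=0,1/n,\dots,1$. With high probability, only $O(\log n)$ labels lie between consecutive grid points. Hence $\mathrm{cw}(G)\le dn/(4(1+\kappa))+o(n)$, and so
$$C_d\le\frac d4(1-\kappa+\kappa^2)=\frac d4-\Big(\frac{\mathsf P_*}2-o_d(1)\Big)\sqrt d.$$

*Lower bound.* Fix a large $d$, and let $G$ be a random $d$-regular graph with $n$ even and large. With high probability, (R4) holds and
$$\mathrm{bw}(G)\ge\frac{dn}4(1-\beta)+d\sqrt n,\qquad\beta=\frac{2\mathsf P_*+o_d(1)}{\sqrt d}\le\frac17 .$$
Let $|S|=(1-\mu)n/2$ with $0\le\mu<1$. If $\mu>1/2$, the spectral bound gives
$$\frac{e(S,\bar S)}{|S|}\ge\frac34(d-2\sqrt d)\ge \frac d2.$$

Suppose $\mu\le1/2$. Let $x_v=-1$ on $S$ and $x_v=1$ elsewhere, and let $q$ be the average of $x_ux_v$ over the edges. The numbers $y_v=(x_v-\mu)/(1+\mu)$ lie in $[-1,1]$ and sum to zero. By regularity, the edge average of $y_uy_v$ is $(q-\mu^2)/(1+\mu)^2$.

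Choose independent signs with means $y_v$. They can be made into a bisection by changing at most $\sqrt n$ signs in expectation. Comparing with the bound on $\mathrm{bw}(G)$ gives $q\le\mu^2+(1+\mu)^2\beta$. Therefore
$$\frac{e(S,\bar S)}{|S|}=\frac d2\cdot\frac{1-q}{1-\mu}\ge\frac d2\Big(1+\mu-\beta\frac{(1+\mu)^2}{1-\mu}\Big)\ge\frac d2(1-\beta).$$
The last step uses $(1+\mu)^2/(1-\mu)\le1+7\mu$ on $[0,\frac12]$. Thus $h(G)\ge d/2-(\mathsf P_*+o_d(1))\sqrt d$. ∎

## 5. Graphs with $m$ edges

We use critically weighted Gaussian sums, as in [CGHV, Ly, G], but attach them to edges. The contribution of a vertex then depends only on its own degree. (I recall the cubic case of this edge labelling from informal work on circuit lower bounds, for which I cannot supply a reference, and claim no novelty for that case.)

### The rule

Let $T$ be a tree with all degrees between 2 and 7. From each $\omega_v$, extract a standard normal $g_v$ and an independent uniform $\eta_v$, so that $\iota$ negates $g_v$ and fixes $\eta_v$. For instance, take the sign of $g_v$ from $2\omega_v-1$, and split the digits of $|2\omega_v-1|$ to generate $|g_v|$ and $\eta_v$.

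For each directed edge $u\to v$, define
$$M^0_{u\to v}=g_v,\qquad M^{j+1}_{u\to v}=\frac{\sum_{w\in N(v)\setminus\{u\}}M^j_{v\to w}}{\sqrt{\deg v-1}},\qquad M_{u\to v}=\frac1{\sqrt R}\sum_{j=0}^{R-1}M^j_{u\to v}.$$
The variable $M^j_{u\to v}$ is standard normal. It uses only labels at distance exactly $j$ from $v$, on $v$'s side of the edge. Hence the variables $M_{v\to w}$, for $w\in N(v)$, are independent standard normals. Telescoping gives
$$\Big\|M_{u\to v}-\frac{\sum_{w\in N(v)\setminus\{u\}}M_{v\to w}}{\sqrt{\deg v-1}}\Big\|_2=\sqrt{2/R}.\tag{1}$$

Select the edge $uv$ when $(M_{u\to v}+M_{v\to u})/\sqrt2>0$. This is an odd local rule. By (1), as $R\to\infty$, the $d$ edge variables at a vertex of degree $d$ converge in law, uniformly in $T$, to standard normals with common correlation
$$\frac1{\sqrt{d-1}}+\frac{d-2}{2(d-1)}=\cos\theta_d,\qquad \theta_d=2\arcsin\frac{1-(d-1)^{-1/2}}2 .$$

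Let $O_j(\rho)$ be the probability that $j$ standard normals with common correlation $\rho$ are all positive. A vertex of degree $d$ meets both selected and unselected edges with probability tending to
$$p_d=1-2O_d(\cos\theta_d).$$
In particular, $p_2=0$.

**Lemma 7.** $p_d<d/15$ for $3\le d\le7$.

*Proof.* Plackett's identity [P] gives
$$O_j'(\rho)=\frac{\binom j2}{2\pi\sqrt{1-\rho^2}}\,O_{j-2}\Big(\frac\rho{1+2\rho}\Big),\qquad O_0=1,\quad O_1=\tfrac12 .$$
Since $O_d(1)=1/2$ and each $O_j$ is nondecreasing,
$$p_d=\frac{\binom d2}\pi\int_0^{\theta_d}O_{d-2}\Big(\frac{\cos\theta}{1+2\cos\theta}\Big)d\theta\ \le\ \binom d2\frac{\theta_d}\pi\, O_{d-2}(\tfrac13).\tag{2}$$

Put $a=\arcsin(1/3)/\pi=0.108173\ldots$. Integrating from $O_j(0)=2^{-j}$ gives $O_2(\frac13)=\frac14+\frac a2$, $O_3(\frac13)=\frac18+\frac{3a}4$, and
$$O_4(\tfrac13)=\frac1{16}+\frac{3a}4+\frac3{2\pi^2}\int_0^{1/3}\frac{\arcsin(s/(1+2s))}{\sqrt{1-s^2}}\,ds<0.15 .$$
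For the inequality, the integrand is at most $1.07\,s/(1+2s)$, and $\int_0^{1/3}s/(1+2s)\,ds=\frac16-\frac14\ln\frac53$. Inclusion–exclusion and symmetry give $O_5(\frac13)=\frac52O_4(\frac13)-\frac18-\frac{5a}4$.

Substituting in (2) gives the following upper bounds.

| $d$ | $\theta_d/\pi$ | $O_{d-2}(1/3)$ | $p_d$ |
|---|---|---|---|
| 3 | 0.0936 | 0.5 | 0.141 |
| 4 | 0.1356 | 0.3041 | 0.248 |
| 5 | 0.1609 | 0.2062 | 0.332 |
| 7 | 0.1913 | 0.1148 | 0.462 |

For $d=6$ we use the integral in (2). We have $0.56<\theta_6<0.1783\pi$, $O_4'\ge3/(4\pi)$ on $[0,1)$, and
$$\frac{\cos\theta}{1+2\cos\theta}\le\frac13-\frac{1-\cos\theta}9.$$
The mean of $1-\cos\theta$ on $[0,\theta_6]$ exceeds $0.05$. So
$$p_6\le15\cdot0.1783\Big(0.15-\frac3{4\pi}\cdot\frac{0.05}9\Big)<0.398 .$$
Each of these five bounds is less than $d/15$. ∎

**Proof of Theorem 3(a).** Repeatedly delete vertices of degree at least 8. Each deletion removes at least 8 edges and lowers the pathwidth by at most $1<8\cdot\frac2{15}$. So we may assume that the maximum degree is at most 7. Discard isolated vertices.

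Pair up the leaves, and join each pair by a new path of length two. If one leaf remains, attach a triangle at it. The resulting supergraph $G'$ has $O(m)$ vertices and all degrees between 2 and 7. By Lemma 7 and $p_2=0$,
$$\sum_{v\in V(G')}p_{\deg v}\le\frac{2m}{15}+1.$$

Fix $\varepsilon>0$ and choose $R$ large. Apply Theorem 4 to the edge rule, taking $K$ to be the edges at a lift of $v$. For the function (E), the selected set $X$ satisfies $\mathbb Ef(X)\le\sum_v(p_{\deg v}+\varepsilon)$. Lemma 6(2) gives
$$\mathrm{pw}(G')\le\frac{2m}{15}+O(\varepsilon m)+O_R(\sqrt{m\log m}).$$
Since $\varepsilon$ is arbitrary, the result follows. ∎

## 6. Subcubic graphs

By Theorem 1, it suffices to find an odd local rule on $T_3$ of cost less than $0.1319$. Following Lichev and Mitsche [LM], we start from the signs of the Gaussian wave and flip vertices that have two neighbours of the opposite sign.

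### The Gaussian wave

Put $Z^{(R)}_v=3^{-1/2}\sum_{u\in N(v)}M_{v\to u}$. This is an invariant Gaussian process with unit variances. By (1),
$$\sum_{u\in N(v)}Z_u^{(R)}-2\sqrt2\,Z_v^{(R)}\to0\quad\text{in }L^2.$$
Its covariances at distance $j$ therefore converge to the numbers $\rho_j$ given by
$$\rho_0=1,\qquad\rho_1=\tfrac{2\sqrt2}3,\qquad\rho_{j+1}=\sqrt2\rho_j-\tfrac12\rho_{j-1}.\tag{3}$$
In particular, $\rho_2=5/6$.

The limit process $Z$ is the Gaussian wave of [CGHV]. It satisfies $\sum_{u\in N(v)}Z_u=2\sqrt2Z_v$. Hence almost surely no vertex has three neighbours of the opposite sign, and the cut edges form a graph of maximum degree at most 2.

Densities below are per vertex, in the usual mass-transport sense. There are $3\cdot2^{k-3}$ paths on $k$ vertices per vertex of $T_3$. So the density of such paths that consist of cut edges is
$$a_k=3\cdot2^{k-3}\,\mathbb P(Z\text{ alternates in sign along a given $k$-vertex path}).$$

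**Lemma 8.** For every $\delta>0$, some odd local rule on $T_3$ has cost at most
$$a_2-a_3+a_4-a_5+a_6-\tfrac12a_7+\delta .$$

*Proof.* First work with $Z$ and independent uniform labels $\eta_v$. Let $H$ consist of the cut edges whose ends both have $\eta_v>\varepsilon$. Almost surely, its components are finite paths. The other cut edges have density at most $3\varepsilon$.

In each component with $j$ edges, flip $\lfloor j/2\rfloor$ alternate interior vertices, starting next to the end with the smaller $\eta$. Each flipped vertex uncuts two edges of $H$, and these pairs are disjoint. It creates at most one new cut edge. So the contribution of the component falls from $j$ to at most
$$\lceil j/2\rceil\le j-(j-1)_++(j-2)_+-(j-3)_++(j-4)_+-\tfrac12(j-5)_+ .$$
To check the inequality, note that the right side is $1,1,2,2$ for $j=1,2,3,4$, and $(j+1)/2$ for $j\ge5$.

The component has $(j-k+2)_+$ subpaths on $k$ vertices, and such subpaths of $H$ have density $(1-\varepsilon)^ka_k$. So the new cut has density at most
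$$a_2-a_3+a_4-a_5+a_6-\tfrac12a_7+O(\varepsilon).$$

To make the rule local, modify only those components that are paths with at most $L$ edges. The resulting loss tends to zero as $L\to\infty$. The output at a vertex now depends on finitely many signs and labels $\eta_v$. Replacing $Z$ by $Z^{(R)}$ therefore changes the cost by $o(1)$ as $R\to\infty$.

The rule is odd, because $\iota$ negates all signs and fixes both $H$ and the labels $\eta_v$. ∎

### Estimating the path densities

Two standard normals with correlation $\rho$ differ in sign with probability $\arccos(\rho)/\pi$. Hence $a_2=\frac3{2\pi}\arccos\rho_1$ and $a_3=\frac3{2\pi}(2\arccos\rho_1-\arccos\rho_2)$. This gives
$$a_2-a_3=\frac3{2\pi}\Big(\arccos\frac56-\arccos\frac{2\sqrt2}3\Big)<0.11739.\tag{4}$$

**Lemma 9.** $a_4<0.01878$, $a_5>0.00689$, $a_6<0.00308$ and $a_7>0.00102$.

*Proof.* **Reduction to a simplex.** Along a path $v_1,\dots,v_k$, put $Y_i=(-1)^i\sqrt{12}\,Z_{v_i}$. Then $a_k=3\cdot2^{k-2}\,\mathbb P(Y_1,\dots,Y_k>0)$. By (3), $Y_i+\sqrt2Y_{i-1}+\frac12Y_{i-2}$ is standard normal and independent of $Y_1,\dots,Y_{i-1}$. So $Y$ has density $\frac14(2\pi)^{-k/2}e^{-q(y)/2}$, where
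$$q(y)=\tfrac34(y_1^2+y_2^2)+\sqrt2y_1y_2+\sum_{i=3}^k\big(y_i+\sqrt2y_{i-1}+\tfrac12y_{i-2}\big)^2 .$$

Put $b=3/\sqrt2$. Substitute $y=r\,(bz_1,z_2,\dots,z_{k-1},bz_k)$, where $z_i\ge0$ and $\sum z_i=1$. Integrating over $r>0$ gives
$$a_k=c_k\,\mathbb E\,S^{-k/2},\qquad c_k=\frac{27\cdot2^{k-6}\,\Gamma(k/2)}{\pi^{k/2}(k-1)!},\qquad S=z^{\mathsf T}Qz,$$
with $z$ uniform on the simplex. For $k\ge4$, the symmetric positive definite matrix $Q$ has:

- diagonal $(\frac92,3,\frac{13}4,\dots,\frac{13}4,3,\frac92)$;
- first off-diagonal $(3,b,\dots,b,3)$;
- second off-diagonal $(\frac b2,\frac12,\dots,\frac12,\frac b2)$;
- all other entries zero.

**Moments.** Let $\xi$ have independent exponential coordinates of mean 1, and put $W=\xi^{\mathsf T}Q\xi$. The vector $\xi/\sum\xi_i$ is uniform on the simplex and independent of $\sum\xi_i$. Hence
$$\mathbb ES=\frac{\mathbb EW}{k(k+1)},\qquad\mathbb ES^2=\frac{\mathbb EW^2}{k(k+1)(k+2)(k+3)}.$$
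Write $r_i$ for the row sums of $Q$. The first four exponential cumulants are $1,1,2,6$, so
$$\mathbb EW=\sum_i(r_i+Q_{ii})=12+\tfrac{15}2k+3\sqrt2(k-2),$$
$$\operatorname{Var}W=4\sum_i r_i^2+8\sum_i r_iQ_{ii}+6\sum_i Q_{ii}^2+2\sum_{i,j}Q_{ij}^2 .$$
This variance is $2223+468\sqrt2$ for $k=4$, and $2991.5+792\sqrt2$ for $k=6$. Put $\mu=\mathbb ES$ and $\nu=\operatorname{Var}S$.

**Lower bounds.** For $k=5,7$, Jensen's inequality gives $\mathbb ES^{-k/2}\ge\mu^{-k/2}$.

**Upper bounds.** For a positive vector $u$, the Cauchy–Schwarz inequality gives
$$S\ge\frac{(\min_i(Qu)_i)^2}{u^{\mathsf T}Qu}.$$
For $k=4$, the vector $u=(5,2,2,5)$ gives $S\ge s:=2.17$. For $k=6$, the vector $u=(1,2,1,1,2,1)$ gives $S\ge s:=1.43$. Set
$$s'=\mu+\frac\nu{\mu-s},\qquad\lambda=\frac\nu{\nu+(\mu-s)^2}.$$
The law with mass $\lambda$ at $s$ and mass $1-\lambda$ at $s'$ has the same first two moments as $S$.

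The function $x^{-k/2}$ has negative third derivative. On $[s,\infty)$ it therefore lies below the quadratic that meets it at $s$ and is tangent to it at $s'$. Taking expectations,
$$\mathbb ES^{-k/2}\le\lambda s^{-k/2}+(1-\lambda)(s')^{-k/2}.$$

**Evaluation.** These closed forms give the following values, with $\mu$ and $\nu$ rounded to five decimals.

| $k$ | $c_k$ | $\mu$ | $\nu$ | $\mathbb ES^{-k/2}$ |
|---|---|---|---|---|
| 4 | $9/(8\pi^2)$ | 2.52426 | 0.09668 | $<0.1647$ |
| 5 | $27/(64\pi^2)$ | 2.07426 | not needed | $>0.1613$ |
| 6 | $9/(20\pi^3)$ | 1.76120 | 0.06721 | $<0.2119$ |
| 7 | $9/(64\pi^3)$ | 1.53059 | not needed | $>0.2254$ |

Multiplying the second and last columns proves the lemma. ∎

**Proof of Theorem 3(b).** By (4) and Lemma 9,
$$a_2-a_3+a_4-a_5+a_6-\tfrac12a_7<0.11739+0.01878-0.00689+0.00308-0.00051=0.13185 .$$
Lemma 8 gives an odd local rule of cost less than $0.1319$. Theorem 1 completes the proof. ∎
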